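\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumptions}[thm]{Assumptions}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\x}{x^{(\epsilon)}}
\newcommand{\y}{y^{(\epsilon)}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\numberwithin{equation}{section}

\begin{document}
\title{Diffusion Limits of\\ Fully Coupled Chaotic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove convergence to a stochastic differential equation for deterministic
fast-slow systems in which the fast chaotic flow depends on the slow
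variables at leading order. The fast attractor may be uniformly hyperbolic,
or singular hyperbolic subject to an eigenvalue condition that holds for the
classical Lorenz equations. No mixing assumption is made. Earlier diffusion
limits for these classes of flows required a skew-product structure. The
proof also gives linear response for every three-dimensional singular
hyperbolic attractor, and response up to fourth order for the classical
Lorenz attractor.
\end{abstract}

\section{Introduction}

Slow variables that are forced by fast deterministic chaos often behave like
a diffusion. Melbourne and Stuart \cite{MS11} proved this for a class of fast
flows that includes the Lorenz equations, when the forcing is additive and
the fast flow is unaffected by the slow variables. In this paper the slow
variables are allowed to act back on the fast flow. We consider the ordinary
differential equations (ODEs)
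\begin{subequations}\label{eq:ode}
\begin{align}
\dot x^{(\eps)}&=\eps^{-1}f_0(\x,\y)+f(\x,\y), & \x(0)&=\xi,\\
\dot y^{(\eps)}&=\eps^{-2}g(\x,\y)+\eps^{-1}h(\x,\y), & \y(0)&=\eta,
\end{align}
\end{subequations}
with $\x\in\R^d$ and $\y\in\R^\ell$. For fixed $x$, let $\phi^x_t$ be the
\emph{frozen flow} generated by $g(x,\cdot)$. We suppose that it has a
chaotic attractor inside a trapping region $U$, with physical measure
$\mu_x$, and that $f_0(x,\cdot)$ has mean zero. The precise hypotheses are
Assumptions~\ref{ass} below.

Write
\[
\Phi_t(x,y)=(x,\phi_t^xy),\qquad \bar v(x)=\int v(x,y)\,d\mu_x(y),\qquad
V=f_0\cdot\nabla_x+h\cdot\nabla_y .
\]
The limit is the It\^o stochastic differential equation (SDE)
\begin{equation}\label{eq:sde}
X(t)=\xi+\int_0^tF(X(s))\,ds+\int_0^t\sqrt{\Sigma(X(s))}\,dW(s),
\end{equation}
where $W$ is a standard Brownian motion in $\R^d$, $\Sigma=\Sigma_0+\Sigma_0^T$, and
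\begin{equation}\label{eq:coeff}
F=\bar f+\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda t}\,
\overline{V(f_0\circ\Phi_t)}\,dt,\qquad
\Sigma_0=\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda t}\,
\overline{f_0\otimes(f_0\circ\Phi_t)}\,dt .
\end{equation}
Weak convergence is denoted by $\to_w$. Our main result is as follows.

\begin{thm}\label{thm:main}
Suppose that Assumptions~\ref{ass} hold. Then the limits \eqref{eq:coeff}
exist, $F$ is $C^1$, and $\Sigma$ is $C^2$ and positive semidefinite. In
particular, for each $\xi\in\R^d$ the SDE \eqref{eq:sde} has a unique solution
$X$ up to explosion.

Suppose that $X$ does not explode, and that the law of $\eta$ is either
$\mu_\xi$ or an absolutely continuous probability measure on $U$. Then for
every $t_*>0$ the solution of \eqref{eq:ode} exists on $[0,t_*]$ with
probability tending to one, and $\x\to_wX$ in $C([0,t_*],\R^d)$ as $\eps\to0$.
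\end{thm}

The drift in \eqref{eq:coeff} contains derivatives of the frozen flow, and
these grow exponentially in $t$. Controlling them is a problem of linear
response, and along the way we prove the following.

\begin{thm}\label{thm:response}
Suppose that items 1--3 of Assumptions~\ref{ass} hold, and let
$v\in C^\infty(\R^d\times\R^\ell)$. Then $\bar v$ is $C^1$. More generally, if
$J\ge1$ is an integer and $\lambda^u>J\lambda^c$ at every equilibrium, then
$\bar v$ is $C^J$.
\end{thm}

We now list the hypotheses.

\begin{assumptions}\label{ass}
\mbox{}
\begin{enumerate}
\item The maps $f_0,f,g,h$ are $C^\infty$. The set $U\subset\R^\ell$ is open
and bounded with smooth boundary, and $g(x,\cdot)$ points strictly inwards on
$\partial U$ for every $x$. We set $\Lambda_x=\bigcap_{t\ge0}\phi_t^x(\overline U)$.

\item One of the following holds.

{\rm(H)} Each $\Lambda_x$ is a hyperbolic set without equilibria, with
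splitting $E^s\oplus\R g\oplus E^u$ and $\dim E^u=m\ge1$.

{\rm(L)} Each $\Lambda_x$ is singular hyperbolic. That is, there is a
continuous invariant splitting $E^s\oplus E^{cu}$ over $\Lambda_x$, with
$\dim E^{cu}=2$, such that
\[
\|D\phi_t^x|E^s\|,\qquad \|D\phi_t^x|E^s\|\,\|(D\phi_t^x|E^{cu})^{-1}\|,\qquad
|\det(D\phi_t^x|E^{cu})|^{-1}
\]
decay exponentially, uniformly on $\Lambda_x$. At each equilibrium in
$\Lambda_x$, the eigenvalues of $D_yg|E^{cu}$ are $\lambda^u$ and $-\lambda^c$
with $\lambda^u>\lambda^c>0$. In this case we set $m=1$.

\item For each $x$ there is a probability measure $\mu_x$ such that
$t^{-1}\int_0^t\delta_{\phi_s^xy}\,ds\to_w\mu_x$ for Lebesgue almost every $y\in U$.

\item $\overline{f_0}(x)=0$ for all $x$.

\item In case {\rm(L)}, $\lambda^u>2\lambda^c$ at every equilibrium.
\end{enumerate}
\end{assumptions}

\begin{remark}\rm
(a) Item 3 holds whenever $\Lambda_x$ is transitive, by \cite{BR75} in case
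(H) and by \cite{APPV} in case (L) with $\ell=3$. The frozen flows need not
be mixing. Transitive Anosov flows on closed manifolds are included, by
embedding the manifold in $\R^\ell$ and adding a normal contraction.

\noindent(b) Let $g(x,\cdot)$ be the Lorenz vector field, with parameters that
depend smoothly on $x$ and stay sufficiently close to $(10,28,8/3)$. By
Tucker \cite{Tucker}, the attractor is robustly transitive and singular
hyperbolic, so items 1--3 hold. Its only equilibrium is the origin, where at
the classical parameters $\lambda^u=(\sqrt{1201}-11)/2$ and $\lambda^c=8/3$.
Hence $\lambda^u/\lambda^c>4.4$, so item 5 holds and
Theorem~\ref{thm:response} applies with $J=4$. Item 4 holds, for example, for
every $f_0$ that is odd under the symmetry $(y_1,y_2,y_3)\mapsto(-y_1,-y_2,y_3)$.

\noindent(c) If $h=0$ and $g,f_0$ are independent of $x$, then $F=\bar f$ and
$\Sigma$ is constant, as in \cite{MS11}.
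\end{remark}

The theorem of \cite{MS11} was extended to multiplicative noise in
\cite{GM13,KM16} and to general $f_0(x,y)$ in \cite{KM17}. Optimal moment
assumptions were reached in \cite{CFKMZ,KKM}; see also \cite{FV}. These papers
treat skew products. The fast motion is then a given signal, and $\x$ is a
continuous function of this signal, in general in a rough path topology. This
description is not available for \eqref{eq:ode}.

The closest earlier result for coupled systems is due to Dolgopyat
\cite{Dolgopyat}. It concerns discrete time, with uniformly or partially
hyperbolic fast dynamics and fast decay of correlations. Particular
mechanical models built from exponentially mixing systems are treated in
\cite{CD,DL}. Engel, Gkogkas and Kuehn \cite{EGK} study coupled flows by adding
a small noise. They consider a weaker mode of convergence, and their
sufficient conditions require correlations to decay fast enough to offset the
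growth of the derivatives of the flow. To our knowledge,
Theorem~\ref{thm:main} is the first diffusion limit for fully coupled flows
without a mixing hypothesis, and the first for fully coupled Lorenz equations.

In case (H), Theorem~\ref{thm:response} is known \cite{Ruelle,BL}. For the
Lorenz attractor, continuity of $\bar v$ is known \cite{AS,BMR}, and
differentiability has been observed numerically \cite{Reick}. Bahsoun and
Galatolo \cite{BG} discovered that a cusp singularity can produce linear
response for interval maps, and they record the Lorenz flow as an open case.

Several of our tools are borrowed. The combination of standard pairs with the
martingale problem is due to Dolgopyat \cite{Dolgopyat,DSL}, and perturbed
test functions go back to \cite{PSV}. Our seminorms are modelled on those of
Gou\"ezel and Liverani \cite{GL}. As with the resolvent in \cite{BL}, averaging
in time produces a spectral gap even when there is no mixing. The main new
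ingredient is Proposition~\ref{prop:discs} in case (L). There we measure a
curve by the flux of the vector field across it, cut curves in the manner of
Yomdin \cite{Yomdin}, and bound the negative moments of the flux of every order
below $\lambda^u/\lambda^c$. We use no cross-section, linearization or stable
foliation.

\section{Standard Discs}

In this section and the next we use only items 1--3 of Assumptions~\ref{ass}.
Fix a closed ball $K\subset\R^d$, an integer $J\ge1$, and $p>J$ such that
$\lambda^u>p\lambda^c$ at all equilibria with $x\in K$. After a cutoff in $y$
outside a neighbourhood of $\overline U$, the frozen flows are complete. The
splittings in item 2 are characterized by cone conditions that persist under
perturbation. Hence they are continuous, with uniform constants, on the
compact set $\Lambda=\bigcup_{x\in K}\{x\}\times\Lambda_x$.

The letters $C,c$ denote positive constants that are uniform in $x\in K$ and
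may change from line to line, and $C_t$ denotes a constant that is bounded for
bounded $t$. We omit $x$ from the notation when it is fixed. Let $D$ be the
closed unit ball in $\R^m$ and $D'=\frac34D$. A \emph{weight} is a smooth
function on $D$ that is supported in $D'$.

\begin{prop}\label{prop:discs}
There are $q\ge J+2$, $N\ge1$, $c_1>0$ and, for each $x\in K$, a class of smooth
maps $\gamma:D\to U$, called \emph{standard discs at $x$}, with a subclass of
\emph{strict} discs, having the following properties. Each standard disc has a
\emph{size} $\rho(\gamma)\in(0,1]$ and satisfies $\|D\gamma\|_{C^{q-1}}\le1$.
\begin{enumerate}
\item[(a)] Every point of $\Lambda_x$ other than an equilibrium is the centre
$\gamma(0)$ of a strict disc. If $\gamma$ is strict at $x$, $\tilde x\in K$ and
$|\tilde x-x|+\|\tilde\gamma-\gamma\|_{C^q}\le c_1\rho(\gamma)$, then $\tilde\gamma$
is standard at $\tilde x$ with size at least $\rho(\gamma)/2$.
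\end{enumerate}
Let $\gamma$ be standard with size $\rho$, and let $t\ge N$. There are finitely
many embeddings $a_i:D\to D$, and smooth functions $\zeta_i\ge0$ supported in
$a_i(D')$ with $\sum\zeta_i=1$ on $D'$, such that the discs
$\gamma_i=\phi_t\circ\gamma\circ a_i$ are strict. Write $\rho_i=\rho(\gamma_i)$ and
$\hat\zeta_i=|\det Da_i|\,\zeta_i\circ a_i$, and for a weight $\psi$ write
$\psi_i=\hat\zeta_i\cdot\psi\circ a_i$. Then:
\begin{enumerate}
\item[(b)] $\|Da_i\|_{C^{q-1}}\le Ce^{-ct}\min\{1,\rho_i/\rho\}$ and $\rho\le C_t\rho_i$.
\item[(c)] For $p-J\le s\le p$ and $1\le k\le J+1$,
\[
\sum_i\|\hat\zeta_i\|_{C^{J+1}}\rho_i^{-s}\le C+Ce^{-ct}\rho^{-s},\qquad
\sum_i\|\psi_i\|_{C^k}\rho_i^{-s}\le C\|\psi\|_{L^1}+Ce^{-ct}\|\psi\|_{C^k}\rho^{-s}.
\]
\item[(d)] $D\phi_t(\gamma\circ a_i)=W_i+D\gamma_i\,A_i+g(\gamma_i)B_i$, where the
matrix functions $W_i,A_i,B_i$ on $D$ satisfy $\|W_i\|_{C^{J+1}}\le Ce^{-ct}$ and
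$\|A_i\|_{C^{J+1}}+\|B_i\|_{C^{J+1}}\le C_t/\rho_i$.
\end{enumerate}
\end{prop}

Note that $\int\psi\,w\circ\phi_t\circ\gamma=\sum_i\int\psi_i\,w\circ\gamma_i$ and
$\sum_i\|\psi_i\|_{L^1}=\|\psi\|_{L^1}$.

\begin{proof}[Proof in case {\rm(L)}]
\emph{Step 1: definitions.} Let $L_t=\bigwedge^2D\phi_t$ be the action on
bivectors. Over $\Lambda$, the line field $\bigwedge^2E^{cu}$ is expanded by $L_t$
and dominates the invariant complement $E^s\wedge\R^\ell$. Extend this line field
continuously to a neighbourhood of $\Lambda$, and let $\cC_\kappa$ be the set of
nonzero bivectors making an angle at most $\kappa$ with it. For
$\omega=v_1\wedge v_2\ne0$, let $\Pi_\omega$ be the orthogonal projection with kernel
$\operatorname{span}\{v_1,v_2\}$. If $\kappa$ is small and $\omega\in\cC_\kappa$, this
kernel is uniformly transverse to $E^s$.

Hence there are $\kappa,c_0>0$ and $C_0\ge1$ with the following property. For
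every large $N$, on some neighbourhood of $\Lambda$, for all $\tau\in[N,2N]$ and
$\omega=v_1\wedge v_2\in\cC_\kappa$,
\begin{equation}\label{eq:cone}
L_\tau\omega\in\cC_{\kappa/2},\qquad
|L_\tau\omega|\ge\max\{e^{c_0\tau},C_0^{-1}\|L_\tau\|\}\,|\omega|,\qquad
\|\Pi_{L_\tau\omega}D\phi_\tau\|\le\tfrac12 .
\end{equation}
Moreover, sufficiently near an equilibrium (depending on $N$),
\begin{equation}\label{eq:saddle}
\|D\phi_\tau\|\le C_0e^{\lambda^u\tau},\qquad
|L_\tau\omega|\ge C_0^{-1}e^{(\lambda^u-\lambda^c)\tau}|\omega| .
\end{equation}

Choose $\nu\in(0,c_0/2]$ with $\lambda^u-p\lambda^c\ge2\nu$ at all equilibria. Let
$C_1=\sup_{K\times U}\|D_yg\|$ and choose $q\ge J+2$ with $q\nu>2C_1$. By Taylor's
theorem and the equivalence of norms on polynomials of degree less than $q$,
there is $A=A(q,\ell)\ge1$ such that for every interval $I$ and curve $z$,
\begin{equation}\label{eq:interp}
|I|^j\sup_{3I}|z^{(j)}|\le A\Bigl(\int_I|z'|+|I|^q\sup_{3I}|z^{(q)}|\Bigr),
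\qquad 1\le j\le q .
\end{equation}
Here $3I$ is the concentric interval of length $3|I|$. Put $A'=4A(6\ell q+1)$.
Let $\theta$ be the power of $2$ in $(\frac12e^{-\nu N},e^{-\nu N}]$, and fix $N$ so
large that
\[
8C_0\theta\le1,\qquad \theta e^{c_0N}\ge4,\qquad
32A^2\theta^qe^{2C_1N}\le1,\qquad 8A'C_0^{2p}e^{-\nu N}\le1 .
\]
Let $U_x=\phi^x_{t'}(U)$, with $t'$ so large that \eqref{eq:cone} holds on
$\overline{U_x}$ for all $x\in K$. Finally, let $r>0$ be sufficiently small and put
$r'=r/(4A)$.

For a curve $\gamma:[-1,1]\to U_x$, put $\omega=g(\gamma)\wedge\gamma'$ and
$\rho(\gamma)=|\omega(0)|$. We call $\gamma$ standard if, on $[-1,1]$,
\[
|\gamma^{(j)}|\le r\quad(1\le j\le q),\qquad \omega\in\cC_\kappa,\qquad
|\omega^{(j)}|\le\rho(\gamma)/2\quad(1\le j\le J+1).
\]
We call it strict if its image lies in $\phi_1(U_x)$ and these conditions hold
with $r/2$, $\kappa/2$ and $\rho(\gamma)/4$. On $\Lambda_x$ we have $g\in E^{cu}$, because
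the $E^s$-component of $g$ is invariant and bounded. So a short segment tangent
to $E^{cu}$ and orthogonal to $g$ is strict. The perturbation in (a) changes
$\omega$ by at most $Cc_1\rho(\gamma)$ in $C^{J+1}$. This proves (a), for small $c_1$.

\emph{Step 2: cutting.} Let $\gamma$ be standard with size $\rho$, let
$\tau\in[N,2N]$, and put $z=\phi_\tau\circ\gamma$. For small $r$ we have
$|z^{(q)}|\le2e^{2C_1N}r$, so that
\begin{equation}\label{eq:top}
\theta^q|z^{(q)}|\le r'/(4A).
\end{equation}
Partition $D'$ into the maximal dyadic intervals $I$ such that $|I|\le\theta$ and
$\int_I|z'|\le r'$. Their lengths are bounded below by a constant. Let $u_I$ be
the midpoint of $I$, let $a_I(u)=u_I+|I|u$, and let $\gamma_I=z\circ a_I$, with
$\rho_I=\rho(\gamma_I)$.

By \eqref{eq:interp} and \eqref{eq:top}, $|\gamma_I^{(j)}|\le2Ar'=r/2$. Next,
$\tilde\omega=g(z)\wedge z'$ equals $L_\tau(\gamma)\omega$, and $L_\tau(\gamma)$ is within
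$O(r)$ of a constant in $C^{J+1}$. Thus, for $1\le j\le J+1$,
\[
|\tilde\omega^{(j)}|\le\|L_\tau(\gamma(u_I))\|\rho\le2C_0|\tilde\omega(u_I)|.
\]
The bivector of $\gamma_I$ is $|I|\,\tilde\omega\circ a_I$, and $2C_0\theta\le\frac14$.
Hence $\gamma_I$ is strict. Moreover,
\begin{equation}\label{eq:dichotomy}
\rho_I\ge2\rho\quad\text{if }|I|=\theta,\qquad\qquad
\int_I|z'|\ge\frac{r'}{4A}\quad\text{if }|I|<\theta .
\end{equation}
The first statement holds because $\rho_I\ge\frac12|I|e^{c_0N}\rho$. For the second,
maximality gives $r'<2|I|\sup_{3I}|z'|$, and we apply \eqref{eq:interp} and
\eqref{eq:top}.

We also need a counting estimate: for any ball of radius $r'$,
\begin{equation}\label{eq:count}
\text{at most $2A'/\theta$ of the arcs $z(I)$ meet the ball.}
\end{equation}
To see this, rescale a dyadic interval of length $\theta$ to unit length. By
\eqref{eq:top}, $z$ and $z'$ are then within $r'$ of $P$ and $P'$, for a polynomial
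$P$ of degree less than $q$. On the intervals $I$ in question, $P$ stays within
$3r'$ of the centre of the ball. Each coordinate of $P$ has at most $q$ intervals
of monotonicity, so these arcs have total length at most $(6\ell q+1)r'$. By
\eqref{eq:dichotomy} there are at most $A'$ of them. This proves \eqref{eq:count}.

Now apply the same construction to each $\gamma_I$, keeping only the intervals
in $a_I^{-1}I=[-\frac12,\frac12]$, and continue. This gives nested dyadic
partitions $\cP_n$ of $D'$ with $c^n\le|I|\le\theta^n$ for $I\in\cP_n$. Write
\[
y_n=\phi_{n\tau}\circ\gamma,\qquad \omega_n=g(y_n)\wedge y_n',\qquad H_n=|y_n'|/|\omega_n| .
\]
For $I\in\cP_n$, the curve $\gamma_I=y_n\circ a_I$ is strict with size
$\rho_I=|I||\omega_n(u_I)|$. Put $Z_n=\sum_{I\in\cP_n}|I|\rho_I^{-p}$ and
$Z_0=\frac32\rho^{-p}$. If $I\in\cP_n$ arises from the second case of
\eqref{eq:dichotomy}, then $r'/(4A)\le2\rho_I|I|^{-1}\int_IH_n$, so
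$|I|\rho_I^{-p}\le C\int_IH_n^p$ by Jensen's inequality. Therefore
\begin{equation}\label{eq:Zrec}
Z_n\le\tfrac12Z_{n-1}+C\int_{D'}H_n^p .
\end{equation}

\emph{Step 3: long passages near equilibria.} Let $B$ be the union of the balls
of radius $r'$ about the equilibria. For $1\le k\le n$, let
\[
E_{n,k}=\{u\in D':y_j(u)\in B\text{ for }n-k<j\le n\}.
\]
Since $r$ is small, these $k$ visits are all to the same ball. Consider the part
of $E_{k,k}$ belonging to one equilibrium. By \eqref{eq:count}, the integral of
$|y_k'|$ over this set is at most $r'(2A'/\theta)^k$. By \eqref{eq:saddle}, on this set
\[
|y_k'|\le C(C_0e^{\lambda^u\tau})^k,\qquad
|\omega_k|\ge c\,(C_0^{-1}e^{(\lambda^u-\lambda^c)\tau})^k\rho .
\]
Hence the integral of $H_k^p=|y_k'|\cdot|y_k'|^{p-1}|\omega_k|^{-p}$ over this set is at most
\[
C\bigl(2A'\theta^{-1}C_0^{2p}e^{-(\lambda^u-p\lambda^c)\tau}\bigr)^k\rho^{-p}\le C2^{-k}\rho^{-p}.
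\]
The ratio $H_k$ does not depend on the parametrization. Summing over the
equilibria, and applying the result to each $\gamma_I$ with $I\in\cP_{n-k}$, we get
\begin{equation}\label{eq:passage}
\int_{E_{n,k}}H_n^p\le C2^{-k}Z_{n-k}.
\end{equation}

\emph{Step 4: the moment bound.} Fix $k$, to be chosen below; the constants $C$
do not depend on $k$. Given $u$ and $n$, let $n_0\le n$ be maximal with
$u\in E_{n_0,k}$. We claim that, at $u$,
\begin{equation}\label{eq:shallow}
H_n\le C2^{-(n-n_0)}H_{n_0}+C_k ,
\end{equation}
and that $H_n\le C_k(2^{-n}\rho^{-1}+1)$ if there is no such $n_0$.

Suppose that $n_0<n$, and let $n_1<\dots<n_l$ be the times in $(n_0,n]$ at which
the orbit is outside $B$. Then $n_1=n_0+1$, $n_{i+1}-n_i\le k$ and $n-n_l\le k$.
Outside $B$ we have $|g|\ge c$, so $y_{n_i}'=b_i\,g(y_{n_i})+O(|\omega_{n_i}|)$ for
some scalars $b_i$ with $|b_1|\le C|y'_{n_0}|$. The flow preserves $g$, so
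\[
|y_j'-b_i\,g(y_j)|\le C_k|\omega_{n_i}|\qquad\text{for }n_i\le j\le n_i+k .
\]
In particular $|b_{i+1}-b_i|\le C_k|\omega_{n_i}|$, and so
$|y_n'|\le C|y'_{n_0}|+C_k\sum_{j\le n}|\omega_j|$. Since $|\omega_{j+1}|\ge2|\omega_j|$,
this gives \eqref{eq:shallow}. If there is no $n_0$, then either $n<k$ or the
orbit is outside $B$ at some time $n_1\le k$. The first case is trivial, and in
the second the same argument applies with $|b_1|\le C_k$. This proves the claim.

Combining \eqref{eq:Zrec}, \eqref{eq:passage} and the claim,
\[
Z_n\le\tfrac12Z_{n-1}+C_k(1+2^{-n}\rho^{-p})+C\sum_{j=k}^n2^{-(n-j)}2^{-k}Z_{j-k}.
\]
Let $Z_n^*=\max_{j\le n}Z_j/(1+(\frac34)^j\rho^{-p})$. It follows that
\[
Z_n^*\le\max\bigl\{Z_{n-1}^*,\ \bigl(\tfrac23+C(\tfrac23)^k\bigr)Z_{n-1}^*+C_k\bigr\}.
\]
Choose $k$ with $C(\frac23)^k\le\frac16$. Then $Z_n^*$ is bounded. By Jensen's
inequality, for $p-J\le s\le p$,
\begin{equation}\label{eq:growth}
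\sum_{I\in\cP_n}|I|\rho_I^{-s}\le C+Ce^{-cn}\rho^{-s}.
\end{equation}

\emph{Step 5: conclusion.} Write $t=n\tau$ with $\tau\in[N,2N]$. List $\cP_n$ as
$I_1,I_2,\dots$ in order of decreasing length, and put $a_i=a_{I_i}$. Property (b)
follows from $c^n\le|I_i|\le\theta^n$ and $\rho_i\ge\frac12|I_i|e^{c_0t}\rho$.

We use the partition of unity of Harvey and Polking \cite{HP}. Take a weight
$\zeta$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$, and set
$\zeta_i=\zeta\circ a_i^{-1}\prod_{j<i}(1-\zeta\circ a_j^{-1})$. Near any point, at most
two factors of each dyadic length are nontrivial. So the $j$th derivative of
$\zeta_i$ is $O(|I_i|^{-j})$, and $\|\hat\zeta_i\|_{C^{J+1}}\le C|I_i|$. The first
inequality in (c) is now \eqref{eq:growth}. For the second, we have
\[
\|\psi_i\|_{C^k}\le C|I_i|\bigl(|\psi(u_{I_i})|+\theta^n\|\psi\|_{C^k}\bigr),
\]
and we may suppose that $n\ge2$. Applying \eqref{eq:growth} to $\gamma_I$ for
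$I\in\cP_{[n/2]}$, and then to $\gamma$,
\[
\sum_i|I_i||\psi(u_{I_i})|\rho_i^{-s}\le C\sum_{I\in\cP_{[n/2]}}|I|\sup_I|\psi|\,(1+e^{-cn}\rho_I^{-s})
\le C\|\psi\|_{L^1}+Ce^{-cn}\|\psi\|_{C^1}\rho^{-s}.
\]
This proves (c).

For (d), let $W_i=(\Pi_{\omega_n}D\phi_t(\gamma))\circ a_i$. Since $D\phi_\tau$ maps the
kernel of $\Pi_{\omega_{j-1}}$ to that of $\Pi_{\omega_j}$, the matrix $W_i$ is the
product of the $n$ matrices $(\Pi_{\omega_j}D\phi_\tau(y_{j-1}))\circ a_i$. Each has norm
at most $\frac12$ by \eqref{eq:cone}. Each is bounded in $C^{J+1}$, because the
curves corresponding to the ancestors of $I_i$ are standard. Hence
$\|W_i\|_{C^{J+1}}\le Cn^{J+1}2^{-n}$. The range of $D\phi_t(\gamma\circ a_i)-W_i$ lies in
the span of $\gamma_i'$ and $g(\gamma_i)$, and Cramer's rule gives the bounds on
$A_i$ and $B_i$.
\end{proof}

\begin{proof}[Proof in case {\rm(H)}]
Here all sizes are equal to $1$ and the construction is classical. Extend $E^u$
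continuously, let $\kappa$ be small, and let $U_x=\phi^x_{t'}(U)$ with $t'$ large. For
small $r$, call $\gamma:D\to U_x$ standard if
$\|r^{-1}(\gamma-\gamma(0))-\iota\|_{C^q}\le\kappa$ for some linear isometry
$\iota:\R^m\to E^u(\gamma(0))$. Call it strict if this holds with $\kappa/2$ and the
image lies in $\phi_1(U_x)$. Then (a) is clear.

We use the usual graph transform and distortion estimates \cite{HPS,GL}, which
say the following for $t\ge N$, with $N$ large depending on $r$. Around
$\phi_t\gamma(u)$, $u\in D'$, the image $\phi_t\gamma(D)$ contains a graph over a ball of
fixed radius in its tangent space, with $C^q$ norm bounded independently of $r$.
The tangent space is as close to $E^u$ as we wish if $t'$ and $N$ are large. Thus
the graph over the ball of radius $r$ is a strict disc $\phi_t\circ\gamma\circ a_u$.
Moreover $\|Da_u\|_{C^{q-1}}\le Ce^{-ct}$, and the derivatives of $\log|\det Da_u|$ of
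orders $1,\dots,q-1$ are bounded.

Choose a maximal set of points $u_i\in D'$ that is $r/4$-separated in the metric
induced by $\phi_t\circ\gamma$, and let $a_i=a_{u_i}$. The sets $a_i(\frac12D)$ cover $D'$,
the sets $a_i(D)$ have bounded overlap, and the maps $a_j^{-1}\circ a_i$ are bounded
in $C^q$. Define $\zeta_i$ as in Step 5. Then
$\|\hat\zeta_i\|_{C^{J+1}}\le C\operatorname{Leb}(a_iD)$ and
$\|\psi\circ a_i\|_{C^k}\le\inf_{a_iD}|\psi|+Ce^{-ct}\|\psi\|_{C^k}$, which gives (c).
Property (d) follows as in Step 5, using the orthogonal projections whose
kernels are spanned by $g$ and the tangent spaces of the images of $\gamma$.
\end{proof}

We now pass to the coupled system in the fast time scale. Let $\Phi_t^\eps$ be
the flow with generator
\[
G_\eps=G+\eps V+\eps^2f\cdot\nabla_x,\qquad G=g\cdot\nabla_y,
\]
so that $\Phi^0_t=\Phi_t$. When $\eps>0$ we suppose that $f_0,f,h$ vanish for
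$x\notin K$. For $\beta\in[0,1]$, a smooth map $\Gamma=(\Gamma^x,\gamma):D\to K\times U$ is
\emph{$\beta$-standard} if $\gamma$ is standard at the \emph{base point} $x=\Gamma^x(0)$
and $\|\Gamma^x-x\|_{C^q}\le\beta\rho(\gamma)$. We put $\rho(\Gamma)=\rho(\gamma)$ and
$s_k=p-J+k$.

\begin{prop}\label{prop:coupled}
There is $t_0\ge N$ with the following property. Let $t\ge t_0$, and let $\beta$ be
small, depending only on an upper bound for $t$. Let $\Gamma$ be $\beta$-standard
with size $\rho$, and let $0\le\eps\le\beta^2\rho$. Then the maps
$\Gamma_i=\Phi_t^\eps\circ\Gamma\circ a_i$ are $\beta/2$-standard, with
$\rho(\Gamma_i)\ge\rho_i/2$ and $\|\Gamma_i-(x,\gamma_i)\|_{C^q}\le C_t\beta\rho_i$. For $0\le k\le J$,
\begin{equation}\label{eq:lyap}
\sum_i\|\psi_i\|_{C^{k+1}}\rho(\Gamma_i)^{-s_k}\le\tfrac12\|\psi\|_{C^{k+1}}\rho^{-s_k}+C\|\psi\|_{L^1}.
\end{equation}
\end{prop}

\begin{proof}
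By (b), $\|\Gamma_i-(x,\gamma_i)\|_{C^q}\le C_t(\beta\rho+\eps)\le C_t\beta\rho_i$. So by (a), the
$y$-component of $\Gamma_i$ is standard at $\Gamma_i^x(0)$, with size at least
$\rho_i/2$. Next, $\Gamma_i^x$ is within $C_t\eps$ of $\Gamma^x\circ a_i$ in $C^q$. Using (b) again,
\[
\|\Gamma_i^x-\Gamma_i^x(0)\|_{C^q}\le C\beta\rho\|Da_i\|_{C^{q-1}}+C_t\eps
\le(Ce^{-ct}+C_t\beta)\beta\rho_i\le\beta\rho_i/4
\]
for large $t_0$ and small $\beta$. Finally, \eqref{eq:lyap} follows from (c).
\end{proof}

\section{The Frozen Flow}

For continuous $w$ on $K\times\overline U$ and $0\le k\le J$, define the seminorms
\[
\|w\|_{k,\beta}=\sup\ \rho(\Gamma)^{s_k}\Bigl|\int\psi\,w\circ\Gamma\Bigr|,\qquad \|w\|_k=\|w\|_{k,0}.
\]
The supremum is over $\beta$-standard $\Gamma$ and weights $\psi$ with
$\|\psi\|_{C^{k+1}}\le1$. For vector-valued functions we sum over components. These
seminorms decrease with $k$ and are at most $C|w|_\infty$, and multiplication by a
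smooth function is bounded for each of them. When $\beta=0$, the estimates below
that involve no $x$-derivative hold in each fibre $\{x\}\times\overline U$ separately.

Iterate Proposition~\ref{prop:coupled} with $\eps=0$ and time steps in $[t_0,2t_0]$.
For all small $\beta$ and all $t\ge t_0$, this gives
\begin{equation}\label{eq:bounded}
\|w\circ\Phi_t\|_{k,\beta}\le C\|w\|_{k,\beta'},\qquad\beta'=2^{-[t/t_0]}\beta .
\end{equation}
Define the time average
\[
Q_Tw=\frac1T\int_T^{2T}w\circ\Phi_t\,dt .
\]
Averaging over small translates of a strict disc at $x_0$ gives an absolutely
continuous probability measure $\pi$ on $U$. By (a) it satisfies
$|\pi(w(x,\cdot))|\le C\|w\|_J$ for all $x$ near $x_0$. By item 3 of
Assumptions~\ref{ass}, $\pi(Q_Tw(x,\cdot))\to\bar w(x)$ as $T\to\infty$. Hence, by
\eqref{eq:bounded} and the compactness of $K$,
\begin{equation}\label{eq:mean}
|\bar w|\le C\|w\|_J .
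\end{equation}

\begin{prop}\label{prop:LY}
Let $1\le i\le k\le J$, and let $t,\beta$ be as in Proposition~\ref{prop:coupled}. For smooth $w$,
\begin{align*}
\|\nabla_y^i(w\circ\Phi_t)\|_{k,\beta}\le{}& Ce^{-ct}\|\nabla_y^iw\|_{k,\beta}+C_t\beta\|\nabla_{x,y}^iw\|_{k,\beta}\\
&+C_t\sum_{i'<i}\bigl(\|\nabla_y^{i'}w\|_{k-1,\beta}+\|\nabla_y^{i'}Gw\|_{k-1,\beta}\bigr).
\end{align*}
\end{prop}

\begin{proof}
By the chain rule and \eqref{eq:bounded}, it suffices to treat
$(\nabla^iw\circ\Phi_t)(D\Phi_te_1,\dots,D\Phi_te_i)$, where the $e_l$ are coordinate
vectors in the $y$-directions. Integrate against $(\Gamma,\psi)$ and split the
integral into the pieces $(\Gamma_j,\psi_j)$. By (d) and
Proposition~\ref{prop:coupled}, on the $j$th piece
\[
D\Phi_te=(0,W_je)+D\Gamma_jA_je+(0,g(\Gamma_j))B_je+R_je,\qquad\|R_j\|_{C^{J+1}}\le C_t\beta .
\]
Replace the arguments $D\Phi_te_l$ by $(0,W_je_l)$, one at a time. By (c), the final
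expression contributes at most $Ce^{-ct}\|\nabla^i_yw\|_{k,\beta}$.

Each error term contains exactly one of $A_j,B_j,R_j$. Those with $R_j$ contribute
at most $C_t\beta\|\nabla^i_{x,y}w\|_{k,\beta}$. The others have the form
\[
\int\tilde\psi\,\partial_u(w'\circ\Gamma_j)\qquad\text{or}\qquad\int\tilde\psi\,(Gw')\circ\Gamma_j,
\]
where $w'$ is a component of $\nabla_y^{i-1}w$ and
$\|\tilde\psi\|_{C^{k+1}}\le C_t\|\psi_j\|_{C^{k+1}}/\rho_j$. Integrate by parts in the first,
and commute $G$ with $\nabla_y^{i-1}$ in the second. Both are then bounded by
$C_t\|\psi_j\|_{C^{k+1}}\rho_j^{-1-s_{k-1}}$ times the sum in the statement. Since
$1+s_{k-1}=s_k$, we can sum over $j$ using (c).
\end{proof}

For $0\le j\le J$, define
\[
|w|_j=\sum_{i+l\le j}\|\nabla_y^iG^lw\|_{J-j+i},\qquad\cN_j(w)=\sum_{k\le j}|\nabla_x^kw|_{j-k}.
\]
Multiplication by a smooth function is bounded for these seminorms, and
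$|w|_{j-1}\le|w|_j$. Commuting $G$ with vector fields in $y$ shows that
$|\nabla_yw|_{j-1}\le C|w|_j$.

Take $\beta=0$, and fix $t_1\ge t_0$ such that the coefficient $Ce^{-ct}$ in
Proposition~\ref{prop:LY} is at most $\frac12$ for $t\ge t_1$. We iterate that
proposition with time steps in $[t_1,2t_1]$, using \eqref{eq:bounded}, induction on
$i$, and the fact that $G$ commutes with $\Phi_t$. For $t\ge t_1$, $i\ge1$ and
$i+l\le j$, we obtain
\begin{equation}\label{eq:LY2}
\|\nabla_y^iG^l(w\circ\Phi_t)\|_{J-j+i}\le Ce^{-ct}\|\nabla_y^iG^lw\|_{J-j+i}
+C\sum_{\substack{i'<i\\ i'+l'\le i+l}}\|\nabla_y^{i'}G^{l'}w\|_{J-j+i'} .
\end{equation}
In particular, $|w\circ\Phi_t|_j\le C|w|_j$ for $t\ge t_1$.

The next result takes the place of decay of correlations.

\begin{prop}\label{prop:gap}
For every sufficiently large $T$, the operator $Q=Q_T$ satisfies
$|Q^nv-\bar v|_J\le Ce^{-cn}\|v\|_{C^{J+1}}$ for all smooth $v$ and all $n\ge0$.
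\end{prop}

\begin{proof}
We work in one fibre, with constants uniform in $x$. Put
$[w]=\|w\|_0+\|Gw\|_0+\|\nabla_yw\|_1$. By \eqref{eq:bounded} and \eqref{eq:LY2},
$[w\circ\phi_t]\le C[w]$ for $t\ge t_1$. Let $\alpha\in(0,1)$. Until $\alpha$ and $T$ are
fixed in Step 4, the constants $C$ depend on neither.

\emph{Step 1: reduction to large discs.} We claim that there are $\rho_0>0$ and
$t_2\ge t_1$ such that, for continuous $w$ and $t\ge t_2$,
\begin{equation}\label{eq:large}
\|w\circ\phi_t\|_0\le\alpha\|w\|_0+C\cS(w).
\end{equation}
Here $\cS(w)$ is the supremum of $|\int\psi\,w\circ\gamma|$ over strict discs of size at
least $\rho_0$ and weights with $\|\psi\|_{C^2}\le1$.

Let $\gamma$ be standard with size $\rho$, and let $\|\psi\|_{C^1}\le1$. If
$\rho^p\le e^{-ct}$, with $c$ as in (c), then this pair contributes at most
$C(\rho^{s_0}+e^{-ct})\|w\|_0$, and the coefficient tends to zero as $t\to\infty$.
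Otherwise $\sum\|\hat\zeta_i\|_{C^2}\rho_i^{-p}\le C$. By (b), replacing $\psi_i$ by
$\psi(a_i(0))\hat\zeta_i$ then costs at most $Ce^{-ct}\|w\|_0$. After this, the terms with
$\rho_i<\rho_0$ contribute at most $C\rho_0^J\|w\|_0$, and the rest at most $C\cS(w)$.
This proves \eqref{eq:large}.

Let $w_\delta$ be the convolution of $w$ with a smooth probability density supported
in the ball of radius $\delta$. By (a), translates of a strict disc by at most
$c_1\rho(\gamma)$ are standard. So we can fix $\delta\le c_1\rho_0/3$ such that, for smooth $w$,
\begin{equation}\label{eq:moll}
\cS(w-w_\delta)\le\alpha\|\nabla_yw\|_1 .
\end{equation}

\emph{Step 2: convergence without a rate.} Let $v$ be a smooth function of $y$ and
let $x_0\in K$. In the fibre over $x$, put $w=Q_{T_0}v-\bar v(x_0)$ with $T_0\ge t_1$,
so that $[w]\le C_v$. By item 3 of Assumptions~\ref{ass}, we can choose $T_0$, and
then a neighbourhood of $x_0$, on which $\cS(w_\delta)\le C_\delta\|w\|_{L^1(U)}\le\alpha$.
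By \eqref{eq:large} and \eqref{eq:moll}, $\|Q_Tw\|_0\le C_v\alpha$ for $T\ge t_2$. By
\eqref{eq:mean}, it follows that $|\bar v(x)-\bar v(x_0)|\le C_v\alpha$. Also
$|Q_TQ_{T_0}v-Q_Tv|_\infty\le C_vT_0/T$. Since $K$ is compact and $\alpha$ is arbitrary,
\begin{equation}\label{eq:qual}
\|Q_Tv-\bar v\|_0\to0\qquad\text{as }T\to\infty,
\end{equation}
uniformly in $x$. The left side is at most $C|v|_\infty$, so the convergence is also
uniform for $v$ in compact subsets of $C(\overline U)$.

\emph{Step 3: approximation.} Let $w$ be smooth with $[w]\le1$ and $\bar w=0$. Put
$w'=w\circ\phi_{t_3}$, with $t_3\ge t_1$ to be chosen. Let $\Omega$ be the union of the
sets $\gamma(D')$ over strict discs of size at least $\rho_0$. Given such a $\gamma$ and
$u_0\in D'$, choose a weight $\zeta\ge0$ of integral one, supported within $\delta$ of
$u_0$, with $\|\zeta\|_{C^1}\le C_\delta$. If $\varpi$ is smooth and supported within $2\delta$ of
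$\gamma(u_0)$, then
\begin{equation}\label{eq:mixture}
\int\varpi w'\,dy=\int_{|b|\le3\delta}\int\zeta(u)\,\varpi(\gamma(u)+b)\,w'(\gamma(u)+b)\,du\,db .
\end{equation}
The discs $\gamma+b$ are standard. So by (c), the modulus of this integral is at most
$C\|\varpi\|_{L^1}+C_\delta e^{-ct_3}\|\varpi\|_{C^1}$. Choose $t_3$ large, independently of $w$
and $x$. Then $|w'_\delta|\le C$ and $|\nabla w'_\delta|\le C_\delta$ on the
$\delta$-neighbourhood of $\Omega$. Hence $w'_\delta|_\Omega$ extends to a function $v$ on
$\overline U$ with $|v|_\infty\le C$ and Lipschitz constant at most $C_\delta$. These functions
lie in a compact set that does not depend on $w$ or $x$.

By \eqref{eq:large} and \eqref{eq:moll}, $\|Q_T(w'-v)\|_0\le C\alpha$ for $T\ge t_2$. Thus
$|\bar v|\le C\alpha$ by \eqref{eq:mean}. Also $\|Q_T(w-w')\|_0\le Ct_3/T$ by
\eqref{eq:bounded}. Together with \eqref{eq:qual}, this shows that
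$\|Q_Tw\|_0\le C\alpha$ for all large $T$, uniformly in $w$ and $x$.

\emph{Step 4: contraction.} We have $GQ_Tw=(w\circ\phi_{2T}-w\circ\phi_T)/T$. So for large
$T$ and all smooth $w$ with $\bar w=0$, Step 3 and \eqref{eq:LY2} give
\[
\|Qw\|_0+\|GQw\|_0\le C\alpha[w],\qquad
\|\nabla_yQw\|_1\le\alpha[w]+C(\|w\|_0+\|Gw\|_0).
\]
Hence $[Qw]\le C[w]$ and $[Q^2w]\le C\alpha[w]$. Fix $\alpha$ with $C\alpha\le\frac12$. Taking
$w=G^l(v-\bar v)$ with $l\le J$ gives the required decay for the terms of
$|\cdot|_J$ with $i=0$. The other terms follow from \eqref{eq:LY2} by induction on $i$.
\end{proof}

We fix such a $T\ge t_1$, so large that the coefficient $Ce^{-cT}$ in
Proposition~\ref{prop:LY} is at most $\frac14$. Write $\|v\|_*$ for the norm in
$C^{2J+1}(K\times\overline U)$. We turn to derivatives in $x$.

\begin{prop}\label{prop:x}
For smooth $w$, $t\ge t_1$ and $j\le J$, we have $\cN_j(w\circ\Phi_t)\le Ct^j\cN_j(w)$. For
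smooth $v$, we have $\bar v\in C^J(K)$ and $\cN_J(Q^nv-\bar v)\le Ce^{-cn}\|v\|_*$.
\end{prop}

\begin{proof}
The difference $\nabla_x^k(w\circ\Phi_t)-(\nabla_x^kw)\circ\Phi_t$ is a sum of smooth multiples
of the functions $(\nabla_y^i\nabla_x^{k'}w)\circ\Phi_t$ with $k'<k$ and $i+k'\le k$. Hence, for $t\ge t_1$,
\begin{equation}\label{eq:comm}
|\nabla_x^k(w\circ\Phi_t)-(\nabla_x^kw)\circ\Phi_t|_{j-k}\le C_t\sum_{k'<k}|\nabla_x^{k'}w|_{j-k'} .
\end{equation}
Split $t$ into steps in $[t_1,2t_1]$ and telescope. Induction on $k$ gives
$|\nabla_x^k(w\circ\Phi_t)|_{j-k}\le Ct^k\cN_j(w)$, which proves the first statement.

Suppose next that $\bar v=0$ and $\|v\|_*\le1$. We show by induction on $k\le J$ that
$u_n=\nabla_x^kQ^nv$ satisfies $|u_n|_{J-k}\le Ce^{-cn}$. The case $k=0$ is
Proposition~\ref{prop:gap}. For $k\ge1$, write $u_{n+1}=Qu_n+e_n$. By \eqref{eq:comm}
and the inductive hypothesis, $|e_n|_{J-k}\le Ce^{-cn}$. With $n'=[\alpha n]$,
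\begin{equation}\label{eq:duhamel}
u_n=\bar u_{n'}+(Q^{n-n'}u_{n'}-\bar u_{n'})+\sum_{l=n'}^{n-1}Q^{n-1-l}e_l .
\end{equation}
We have the crude bound $\|u_{n'}\|_{C^{J+1}}\le C^{n'+1}$. So for a small constant
$\alpha>0$, Proposition~\ref{prop:gap} gives $|u_n-\bar u_{n'}|_{J-k}\le Ce^{-cn}$. By
\eqref{eq:mean}, $|\bar u_{n+1}-\bar u_n|=|\bar e_n|\le Ce^{-cn}$. Hence
$|u_n-u_\infty|_{J-k}\le Ce^{-cn}$ for some function $u_\infty$ of $x$ alone.

To identify $u_\infty$, take the measure $\pi$ used in the proof of \eqref{eq:mean}.
Near $x_0$, the functions $x\mapsto\pi(Q^nv(x,\cdot))$ converge uniformly to $0$, and
their $k$th derivatives converge uniformly to $u_\infty$. So $u_\infty=0$, and the
induction is complete.

For general $v$, apply this to $Qv-v$, which has mean zero. The functions
$x\mapsto\pi(Q^nv(x,\cdot))$ are then Cauchy in $C^J$ near $x_0$, and they converge to
$\bar v$. Summing the estimates for $Q^l(Qv-v)$ over $l\ge n$ gives the result.
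\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:response}]
For any ball $K$ we can choose $p>J$ with $\lambda^u>p\lambda^c$ over $K$, and
Proposition~\ref{prop:x} applies. The value $J=1$ is always allowed.
\end{proof}

By Proposition~\ref{prop:x} and \eqref{eq:mean}, for smooth $w$, $j\le J$ and every $n\ge1$,
\begin{equation}\label{eq:Cj}
\|\bar w\|_{C^j}\le C\cN_j(\bar w)\le Cn^j\cN_j(w)+Ce^{-cn}\|w\|_* .
\end{equation}

\section{Diffusion Limit}

From now on all of Assumptions~\ref{ass} hold, and we take $J=2$ and $p>2$. Define
\[
S_\lambda w=\frac1T\int_T^{2T}\!\!\int_0^se^{\lambda(s-t)}\,w\circ\Phi_t\,dt\,ds,\qquad
\chi_n[w]=\sum_{k<n}S_0Q^kw .
\]
Then $GS_0w=Qw-w$, so that $G\chi_n[w]=Q^nw-w$. Note that $S_\lambda Qw$ is an integral
of $w\circ\Phi_t$ over $t\in[T,4T]$, so the estimates of Section 3 apply to it.

\begin{prop}\label{prop:coeff}
The limits \eqref{eq:coeff} exist, and $\Sigma$ is positive semidefinite. Moreover
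$\bar f+\overline{V\chi_n[f_0]}\to F$ in $C^1(K)$ and
$\overline{f_0\otimes\chi_n[f_0]}\to\Sigma_0$ in $C^2(K)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:x}, $\cN_2(S_\lambda Q^kf_0)\le Ce^{-ck}$ for $\lambda\in[0,1]$. Apply
\eqref{eq:Cj} to $w=VS_0Q^kf_0$ with $j=1$, and to $w=f_0\otimes S_0Q^kf_0$ with $j=2$.
In both cases $\cN_j(w)\le Ce^{-ck}$ and $\|w\|_*\le C^{k+1}$. Taking $n$ to be a large
multiple of $k+1$ gives $\|\bar w\|_{C^j}\le Ce^{-ck}$. So the two sequences converge in
the stated norms.

To identify their limits, let $\cL w$ be either $\overline{Vw}(x)$ or
$\overline{f_0\otimes w}(x)$, so that $|\cL w|\le C\cN_1(w)$. By Proposition~\ref{prop:x},
the integral $R_\lambda(w)=\int_0^\infty e^{-\lambda t}\cL(w\circ\Phi_t)\,dt$ converges for
$\lambda>0$, and $R_\lambda(Q^nf_0)\to0$ as $n\to\infty$. A change of variables gives
\[
R_\lambda(Qw)=m_\lambda R_\lambda(w)-\cL S_\lambda w,\qquad m_\lambda=\frac1T\int_T^{2T}e^{\lambda s}\,ds\ge1 .
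\]
Hence $R_\lambda(f_0)=\sum_{k\ge0}m_\lambda^{-k-1}\cL S_\lambda Q^kf_0$. By dominated convergence
this tends to $\sum_k\cL S_0Q^kf_0$ as $\lambda\downarrow0$. Finally, $\Sigma\ge0$ because
autocorrelation functions and $e^{-\lambda|t|}$ are both positive definite.
\end{proof}

Next we extend the decay estimates to discs that do not lie in a single fibre.

\begin{prop}\label{prop:tilt}
Let $v$ be smooth. For small $\beta$, $\|Q^nv-\bar v\|_{0,\beta}\le Ce^{-cn}\|v\|_*$. If
$\bar v=0$, $n_*\ge1$ and $\beta n_*$ is sufficiently small, then
\[
\|\nabla_{x,y}Q^nv\|_{2,\beta}\le C_v(e^{-cn}+\beta n_*)\qquad\text{for }0\le n\le n_* .
\]
\end{prop}

\begin{proof}
Replacing $\Gamma^x$ by $\Gamma^x(0)$ shows that
$\|w\|_{0,\beta'}\le\|w\|_0+C\beta'|\nabla_xw|_\infty$. Take $w=Q^{n'}v-\bar v$ with $n'=[\alpha n]$.
Then $|\nabla_xw|_\infty\le C^{n'+1}\|v\|_*$. By \eqref{eq:bounded} and Proposition~\ref{prop:gap},
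\[
\|Q^{n-n'}w\|_{0,\beta}\le C\bigl(e^{-cn'}+2^{-(n-n')}C^{n'}\bigr)\|v\|_* .
\]
For small $\alpha$, this gives the first statement.

Now let $\bar v=0$, and put $u_n=\nabla_xQ^nv$, $b_n=\|\nabla_yQ^nv\|_{2,\beta}$ and
$M=\max_{n\le n_*}\|u_n\|_{2,\beta}$. Apply Proposition~\ref{prop:LY} with $i=1$, $k=2$,
together with the first statement for $v$ and $Gv$. This gives
$b_{n+1}\le\frac12b_n+C_ve^{-cn}+C\beta M$. So $b_n\le C_ve^{-cn}+C\beta M$ for $n\le n_*$.

Consider \eqref{eq:duhamel} with $k=1$ and small $\alpha$, in the seminorm
$\|\cdot\|_{2,\beta}$. Its first term is exponentially small by
Proposition~\ref{prop:x} and \eqref{eq:mean}. So is the second, by the first
statement of the present proposition. Also
\[
e_l=\frac1T\int_T^{2T}\nabla_x\phi_t^x\cdot(\nabla_yQ^lv)\circ\Phi_t\,dt,
\]
so $\|e_l\|_{2,\beta}\le Cb_l$. Hence $\|u_n\|_{2,\beta}\le C_ve^{-cn}+C\beta n_*M$. For small
$\beta n_*$ this gives $M\le C_v$, and the result follows.
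\end{proof}

In the next two propositions, $f_0,f,h$ vanish for $x$ outside a compact subset
of the interior of $K$. Then $F$ and $\Sigma$ have compact support. A positive
semidefinite $C^2$ matrix function with bounded second derivatives has a
Lipschitz square root \cite[Theorem~5.2.3]{SV}. So \eqref{eq:sde} has Lipschitz
coefficients, and the martingale problem for
\[
\cA\varphi=F\cdot\nabla\varphi+\tfrac12\operatorname{tr}(\Sigma\nabla^2\varphi)
\]
is well posed. We set $\beta=|\log\eps|^{-5}$.

\begin{prop}\label{prop:test}
For every smooth $\varphi:\R^d\to\R$ there are smooth functions $\varphi^\eps$ on
$K\times\overline U$ such that $|\varphi^\eps-\varphi|_\infty\to0$ and
$\|\eps^{-2}G_\eps\varphi^\eps-\cA\varphi\|_{2,\beta}\to0$ as $\eps\to0$.
\end{prop}

\begin{proof}
Let $v=V\varphi=f_0\cdot\nabla\varphi$. Then $\bar v=0$ and $\chi_n[v]=\chi_n[f_0]\cdot\nabla\varphi$.
Fix $k,l\ge1$, let $n=[\log^2\eps]$, and put
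\[
v'=f\cdot\nabla\varphi+V\chi_k[v],\qquad \varphi^\eps=\varphi+\eps\chi_n[v]+\eps^2\chi_l[v'] .
\]
Then $|\varphi^\eps-\varphi|_\infty=O(\eps n)$, and
\[
\eps^{-2}G_\eps\varphi^\eps=\eps^{-1}Q^nv+V(\chi_n[v]-\chi_k[v])+\eps f\cdot\nabla_x\chi_n[v]+Q^lv'+O(\eps),
\]
where the last term is measured in the supremum norm. We apply
Proposition~\ref{prop:tilt} with $n_*=n$, noting that $\beta n^2\to0$. In the seminorm
$\|\cdot\|_{2,\beta}$, the first and third terms tend to zero, and the second is at most
$Ce^{-ck}+o(1)$. The fourth is within $C_ke^{-cl}$ of $\overline{v'}$. By
Proposition~\ref{prop:coeff}, $\overline{v'}\to\cA\varphi$ uniformly as $k\to\infty$. Choose $k$
large and then $l$ large. A diagonal argument completes the proof.
\end{proof}

A \emph{pair} $(\Gamma,\psi)$ consists of a $\beta$-standard disc and a weight that is a
probability density. It carries the probability measure $\Gamma_*(\psi\,du)$. We put
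$L(\Gamma,\psi)=\|\psi\|_{C^3}\rho(\Gamma)^{-p}$, and note that $L\ge c\rho(\Gamma)^{-p}\ge c$.

\begin{prop}\label{prop:pair}
Suppose that the initial condition for \eqref{eq:ode} is distributed according to
a pair, which may depend on $\eps$. If $L$ stays bounded and the base points
converge to $\xi$, then $\x\to_wX$ in $C([0,t_*],\R^d)$.
\end{prop}

\begin{proof}
Let $z_k=(x_k,y_k)$ be the solution at time $k\eps^2t_0$, and let
$k_*=[t_*/(\eps^2t_0)]+1$. On an extended probability space we construct random
pairs $(\Gamma^k,\psi^k)$ and points $u_k\in D'$ with $z_k=\Gamma^k(u_k)$, starting from the
given pair. The construction stops at
\[
k_\dagger=\min\{k:\rho(\Gamma^k)<\eps/\beta^2\}.
\]
For $k<k_\dagger$, apply Proposition~\ref{prop:coupled} to $(\Gamma^k,\psi^k)$ with $t=t_0$.
Choose the index $i$ with probability $\zeta_i(u_k)$, and set $\Gamma^{k+1}=\Gamma_i$,
$\psi^{k+1}=\psi_i/\int\psi_i$ and $u_{k+1}=a_i^{-1}u_k$. Let $\cF_k$ be generated by the
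first $k\wedge k_\dagger$ indices. On $\{k\le k_\dagger\}$, the conditional density of $u_k$ given
$\cF_k$ is $\psi^k$, and $x_k$ is within $\beta$ of the base point $\hat x_k$ of
$\Gamma^{k\wedge k_\dagger}$, which is $\cF_k$-measurable.

Write $L_k=L(\Gamma^k,\psi^k)$. By \eqref{eq:lyap}, $\E(L_{k+1}\mid\cF_k)\le\frac12L_k+C$ on
$\{k<k_\dagger\}$. Hence $\E(L_k1_{\{k\le k_\dagger\}})\le C$ for all $k$. By Markov's
inequality, and since $p>2$,
\begin{equation}\label{eq:death}
\mathbb P(k_\dagger\le k_*)\le C\eps^{-2}(\eps/\beta^2)^p\to0 .
\end{equation}

Let $\varphi$ be smooth, and let $e^\eps=\eps^{-2}G_\eps\varphi^\eps-\cA\varphi$ be the error in
Proposition~\ref{prop:test}. Put
\[
M_k=\varphi(x_k)-\int_0^{k\eps^2t_0}\cA\varphi(\x(s))\,ds,\qquad
\Delta_k=\eps^2\int_{t_0}^{2t_0}e^\eps(\Phi_t^\eps z_k)\,dt .
\]
The variables $M_k$ with $k\le k_*$ are uniformly bounded. Since
$|\varphi^\eps-\varphi|_\infty\to0$ and $|x_{k+1}-x_k|\le C\eps$, we have
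$M_{k'}-M_k=\sum_{k\le j<k'}\Delta_j+o(1)$, uniformly in $k,k'$ and the initial condition.
By Proposition~\ref{prop:coupled},
\[
|\E(\Delta_k\mid\cF_k)|\le C\eps^2\|e^\eps\|_{2,\beta}L_k\qquad\text{on }\{k<k_\dagger\}.
\]
Let $\sigma\le\sigma'\le k_*$ be stopping times, and let $Y$ be $\cF_\sigma$-measurable with
$|Y|\le1$. Sum the last estimate over $\sigma\le k<\sigma'\wedge k_\dagger$ and use
\eqref{eq:death}. This gives
\begin{equation}\label{eq:mart}
\E\bigl(Y(M_{\sigma'}-M_\sigma)\bigr)\to0\qquad\text{uniformly in }\sigma,\sigma',Y .
\end{equation}

Apply \eqref{eq:mart} to $\varphi(x)=|x|^2$ and to the coordinate functions:
\[
\E|x_{\sigma'}-x_\sigma|^2=\E\bigl(|x_{\sigma'}|^2-|x_\sigma|^2-2\hat x_\sigma\cdot(x_{\sigma'}-x_\sigma)\bigr)+o(1)
\le C\eps^2\E(\sigma'-\sigma)+o(1).
\]
By Aldous's criterion \cite[Theorem~16.10]{Billingsley}, the adapted step processes
$t\mapsto\hat x_{[t/(\eps^2t_0)]}$ are tight. With probability tending to one, they are
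uniformly within $\beta+C\eps$ of the continuous processes $\x$. Hence $\x$ is tight in
$C([0,t_*],\R^d)$.

Finally, take $\sigma,\sigma'$ deterministic in \eqref{eq:mart}, and let $Y$ be a bounded
Lipschitz function of finitely many $\hat x_k$ with $k\le\sigma$. It follows that every
limit point of $\x$ solves the martingale problem for $\cA$ with initial value $\xi$.
So the only limit point is $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements about $F$ and $\Sigma$ follow from Proposition~\ref{prop:coeff}, since
$K$ is arbitrary. In particular, $F$ and $\sqrt\Sigma$ are locally Lipschitz.

Multiply $f_0,f,h$ by a smooth compactly supported function of $x$ that equals one
on a large ball. This preserves Assumptions~\ref{ass}, and it changes neither
\eqref{eq:ode} nor \eqref{eq:sde} inside that ball. Since $X$ does not explode, it
stays well inside the ball up to time $t_*$ with probability as close to one as we
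wish. So it suffices to prove convergence in the compactly supported case, where
Proposition~\ref{prop:pair} is available.

Suppose that the law of $\eta$ is absolutely continuous. The stable manifolds of
the equilibria have measure zero. So for almost every $y\in U$, the orbit
$\phi_t^\xi y$ accumulates at a point of $\Lambda_\xi$ that is not an equilibrium. By (a),
this point is the centre of a strict disc $\gamma$. Choose $t$ with $\phi^\xi_ty$ very
close to $\gamma(0)$. As in \eqref{eq:mixture}, the image under $\phi_t^\xi$ of any smooth
probability density supported near $y$ is a mixture of pairs on the translates
$\gamma+b$ with $|b|\le c_1\rho(\gamma)/2$. Since
$\Phi_t^\eps\circ\Phi_{-t}=\mathrm{id}+O(\eps)$ in $C^q$, the discs
$\Phi_t^\eps\circ\Phi_{-t}\circ(\xi,\gamma+b)$ are $\beta$-standard for small $\eps$. A time shift of
$\eps^2t$ changes $\x$ by $O(\eps)$. So Proposition~\ref{prop:pair} and dominated
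convergence give $\x\to_wX$ for such initial densities. Their convex combinations
are dense in total variation among absolutely continuous laws on $U$, and the
result follows.

Suppose now that $\eta$ has law $\mu_\xi$. Let $\Psi$ be bounded and continuous on
$C([0,t_*],\R^d)$, and let $w_\eps(\eta)=\Psi(\x)-\E\Psi(X)$. This is a continuous
function of $\eta$. Let $\pi$ be the measure used in the proof of \eqref{eq:mean}, with
$x_0=\xi$. By (c), for $t\ge N$ the measure $(\phi_t^\xi)_*\pi$ is a mixture of pairs in the
fibre over $\xi$, and the mean of $L$ is bounded independently of $t$. The
convergence in Proposition~\ref{prop:pair} is uniform over such pairs with $L$
bounded, because the pair may depend on $\eps$. Therefore
\[
|\mu_\xi(w_\eps)|\le\sup_{t\ge N}|\pi(w_\eps\circ\phi_t^\xi)|\to0 ,
\]
and the proof is complete.
\end{proof}

\section{Conclusions}

For hyperbolic attractors and for the Lorenz attractor, a diffusion limit needs
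neither a skew-product structure nor mixing. The feedback of the slow variables
enters the limiting SDE through the $x$-dependence of the frozen statistics and
through the response term in \eqref{eq:coeff}.

Some questions remain. We have not removed the condition $\lambda^u>2\lambda^c$ from
Theorem~\ref{thm:main}, and we do not know whether it is necessary. It is used
twice. It makes $\Sigma$ twice differentiable, so that no ellipticity is needed for
uniqueness. It also gives \eqref{eq:death}, which excludes passages so close to an
equilibrium that the coupling overwhelms the flux.

Also, the theorems of \cite{MS11,KM17,CFKMZ} cover some skew products that ours
does not. They allow finite smoothness, more general invariant measures, and
H\'enon-like attractors, whereas our argument uses hyperbolicity that persists
under perturbation. Finite smoothness would be of particular interest for Lorenz
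families, since $f_0=v-\bar v$ is in general only known to be $C^4$ in $x$.

\end{document}
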